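\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\pa{\partial}\def\les{\lesssim}
\def\ve{\varepsilon}\def\la{\lambda}\def\bY{\overline Y}\def\bX{\overline X}\def\bn{\bar n}
\def\cE{\mathcal E}\def\cH{\mathcal H}\def\cY{\mathcal Y}\def\cW{\mathcal W}
\def\cM{\mathcal M}\def\cF{\mathcal F}\def\cS{\mathcal S}\def\cL{\mathcal L}
\def\cP{\mathcal P}\def\cD{\mathcal D}\def\sE{\mathsf E}\def\fb{\mathfrak b}

\title[Well-posedness for timelike minimal surfaces]{Well-posedness for the timelike minimal surface equation in the full subcritical range in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

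\begin{document}
\begin{abstract}
We prove that the timelike minimal surface equation in three space dimensions and arbitrary co-dimension is well posed for small data in $H^s$ for every $s>\frac52$, the scaling exponent. Moschidis and Rodnianski proved this for $s>\frac52+\frac16$. The statement fails for $s\le\frac52$. The proof uses no Strichartz estimates. Its main step is an algebra property for $X^{s,b}$ spaces adapted to the induced metric, which we obtain from transversality in a gauge where the metric is quadratic in the waves.
\end{abstract}
\maketitle

\section{Introduction}

We study the Cauchy problem for timelike immersions $Y:I\times\T^3\to\mathcal N=\R\times\T^3\times\R^{n-3}$ whose induced metric $g$ and second fundamental form $k$ satisfy
\begin{equation}\label{min}
g^{\alpha\beta}k_{\alpha\beta}=0.
\end{equation}
For a graph this is a system of wave equations $g^{\alpha\beta}(\pa u)\pa_\alpha\pa_\beta u=0$, and its scaling preserves $\dot H^{5/2}$.

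Energy estimates give well-posedness in $H^s$ for $s>\frac72$ \cite{HKM}. Strichartz estimates for rough metrics \cite{BC,Ta2} lower this exponent, and for general quasilinear wave equations they lead to the range $s>3$ of Smith and Tataru \cite{ST}. Further progress uses the structure of \eqref{min}. Ai, Ifrim and Tataru \cite{AIT} reached $s>\frac52+\frac14$ in co-dimension one. Moschidis and Rodnianski \cite{MR} reached $s>\frac52+\frac16$ in every co-dimension. Their $\frac16$ is the loss in the Strichartz estimate for metrics with $\pa g\in L^1L^\infty$, and they raised the possibility that their exponent is close to the true threshold. For radial solutions in two space dimensions the scaling exponent was reached by Wang and Zhou \cite{WZ}.

We show that in three dimensions the threshold is given by scaling. Here is an informal statement; the precise ones are Theorems \ref{thm:main} and \ref{thm:sharp}.

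\begin{theorem}
Let $s>\frac52$. Data at a small distance $\cD$ from the flat data in $H^s\times H^{s-1}$ have a development $Y$ on a unit time interval, with
\[
\sum_{l=0}^2\|\pa^l(Y-Y_0)\|_{L^\infty H^{s-l}}\le C\cD .
\]
It is the unique limit of smooth developments and depends continuously on the data. This fails for $s\le\frac52$.
\end{theorem}

Uniqueness is meant as in \cite{AIT}. We do not claim the $L^1L^\infty$ bound for $\pa g$ proved in \cite{MR}, or their geometric uniqueness theorem, in the larger range.

\subsection{The null form and the gauge}
The first derivatives of $u$ solve an equation of wave map type, with nonlinearity
\begin{equation}\label{Q0}
2g^{\alpha\beta}\pa_\alpha a\,\pa_\beta v=\Box_g(av)-a\Box_gv-v\Box_ga.
\end{equation}
As for wave maps \cite{KM}, the issue is therefore an algebra property for $X^{s,b}$ spaces. Such spaces were adapted to variable coefficients in \cite{Ta1,GT,GJT}. Our metric is much rougher than in those works: its regularity is $H^{3/2+}$.

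Following \cite{AIT}, we consider the solutions $Y^\nu$ whose data are truncated at frequency $\nu$. We parametrize them so that $V=\nu\pa_\nu Y^\nu$ is normal to the surface, in the spirit of the caloric gauge \cite{Tao}. Then $\nu\pa_\nu g=-2V\cdot k$ is quadratic in the waves. The use of a gauge with this feature comes from \cite{MR}, where a different gauge is constructed.

\subsection{Counting time intervals}
Suppose that time can be cut into $N(\theta)$ intervals on which waves keep their direction up to an angle $\theta$. On one such interval, transversality shows that a product of two waves at angle $\theta$ gains a factor $\theta$ in $X^{s,b}$. The intervals add in $\ell^2$, so the algebra property holds if $N(\theta)\les\theta^{-2}$.

Conversely, let $\fb(I)$ be the multiplier norm of the waves on an interval $I$. In our gauge directions change on $I$ by $\fb(I)^2$. So $N(\theta)\les\theta^{-2}$ follows from $\sum_I\fb(I)^4\les1$. We deduce this $\ell^4$ bound from transversality and the same count $N(\theta)\les\theta^{-2}$, which closes the argument.

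Subdivisions of time adapted to a rough metric go back to \cite{BC,Ta2}, and their use in controlling the angular spreading of energy appears in \cite{KST}. Bilinear estimates were derived from transversality in physical space in \cite{KRT}; see also \cite{WZ}. The $\ell^4$ bound uses the broad--narrow decomposition of Bourgain and Guth \cite{BG}. The only result on \eqref{min} that we use is the classical local theory of smooth solutions.

\section{Notations and useful relations}

\subsection{The initial value problem}
Points of $\mathcal N$ are written $(y,u)\in(\R\times\T^3)\times\R^{n-3}$, and $\mathbf m$ is the Minkowski metric. As in \cite{MR}, an \emph{initial data set} is a spacelike immersion $\bY=(\bX,\bar u):\T^3\to\mathcal N$ with a unit timelike normal $\bn$. A \emph{development} is a timelike solution of \eqref{min} which equals $\bY$ and is tangent to $\bn$ at $t=0$. The flat solution is $Y_0(t,x)=(t,x,0)$, with data $(\bY_0,\bn_0)$.

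Let $e_0=(1,0,0,0)$. For data near the flat ones there is a unique $u_1$ with $(e_0,u_1)\in\operatorname{span}(\pa_i\bY,\bn)$. Each of $u_1,\bn$ is an analytic function of $\pa\bY$ and the other. We may therefore use $(\bY,u_1)$ as data.

\subsection{Graphs}
For a minimal graph $u(y)$ put $\phi=\pa_yu$, so that $g_{\alpha\beta}=\mathbf m_{\alpha\beta}+\phi_\alpha\cdot\phi_\beta$. Equation \eqref{min} says that $\Box_gY=0$. Hence $\Box_g=g^{\alpha\beta}\pa_{y^\alpha}\pa_{y^\beta}$ and $\Box_gu=0$. We write $\langle df,dh\rangle=g^{\alpha\beta}\pa_\alpha f\pa_\beta h$. The letter $A$ denotes any analytic function of $\phi$, and in schematic formulas we omit indices and finite sums.

A variation $w$ of $u$ changes $g^{\alpha\beta}$ by $-\nabla^\alpha w\cdot\nabla^\beta u-\nabla^\beta w\cdot\nabla^\alpha u$. So the linearized equation, which is also satisfied by each $\phi_\alpha$, has the form
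\begin{equation}\label{lin}
\Box_gw=A\langle d\phi,dw\rangle .
\end{equation}
In the same way,
\begin{equation}\label{diff}
\begin{aligned}
{}[\Box_g,\pa_y]f&=A\langle d\phi,d\pa_yf\rangle,\\
\pa_y\langle df,dh\rangle&=\langle d\pa_yf,dh\rangle+\langle df,d\pa_yh\rangle+A\langle d\phi,df\rangle\pa_yh+A\langle d\phi,dh\rangle\pa_yf.
\end{aligned}
\end{equation}

\subsection{Constants}
Put
\[
\sigma=\min(s-\tfrac52,\tfrac1{10}),\quad s_0=\tfrac52+\sigma,\quad\gamma=\tfrac\sigma{10},\quad b=\tfrac12+\delta,\quad\tfrac1p=1-4\delta,\quad\bar\nu=\nu^{1+\delta/2},
\]
where $\delta$ is a small absolute multiple of $\sigma$. Next choose $N=N(\delta)\gg\delta^{-2}$, then $M\gg N/\delta+s$, and finally a small $\ve>0$. Implicit constants may depend on $s,n,\delta,N,M$, but not on $\ve$. In an exponent, $C$ is an absolute constant, while $C_\delta$ may depend on $\delta$.

\subsection{Frequencies and cubes}
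On $\R\times\T^3$ we write $z=(t,x)$, $\pa=\pa_z$, $D=\pa/i$ and $\Lambda=\langle D\rangle$. All frequencies are \emph{space-time} frequencies. The Littlewood--Paley multipliers $P_\la$, $\la=1,2,4,\dots$, have real even symbols and satisfy $\sum P_\la^2=1$. A function \emph{has frequency $\la$} if its Fourier support lies in $\{\langle\zeta\rangle\sim\la\}$, and $\tilde P_\la$ is a smooth cutoff to such a set. We write $\|\cdot\|_0$ for the space-time $L^2$ norm and $v^h=v(\cdot+h)$.

A dyadic space-time cube $Q$ has side $\ell$ and time interval $I_Q$. For each $\ell\le1$ fix smooth partitions of unity $\chi_I(t)$ and $\chi_Q$, of product form, supported in $2I$ and $2Q$. A tilde marks a larger cutoff at the same scale.

In a computation at frequency $\la$, an operator is \emph{negligible} if it is $O(\la^{-100/\delta})$ from $H^{-2}$ to $H^2$; so is the error that it produces. Let $q$ be a symbol supported at frequency $\la$ and smooth at a scale $R$. Let $F$ be a bounded function, smooth to order $M/2-5$ at the scale $\la^{\delta/2}/R$. By integration by parts, the following are negligible: $q(D)$ between two cutoffs whose supports are $\gtrsim\la^{\delta/2}/R$ apart; $F$ between two Fourier cutoffs whose supports are $\gtrsim R$ apart, one of them at frequency $\la$; and the remainder in
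\begin{equation}\label{exp}
[q(D),F]=\sum_{1\le|j|<N}\frac1{j!}(D^jF)\,q^{(j)}(D)+\text{remainder}.
\end{equation}
We discard such errors. Where smallness is needed, they contain a coefficient of size $O(\ve)$.

\section{The main results}

\begin{theorem}[Existence and continuity]\label{thm:main}
Let $s>\frac52$ and $n\ge4$. There are $\epsilon,C>0$ such that every initial data set with
\[
\cD=\|\bY-\bY_0\|_{H^s}+\|\bn-\bn_0\|_{H^{s-1}}<\epsilon
\]
has a development $Y:[-1,1]\times\T^3\to\mathcal N$, with $y$-component $\bX(x)+te_0$, satisfying
\begin{equation}\label{main}
\sum_{l=0}^2\|\pa^l(Y-Y_0)\|_{C([-1,1];H^{s-l})}\le C\cD .
\end{equation}
For smooth data, $Y$ is the classical smooth solution. The map from the data to $Y$ is continuous in these norms, and so it is the unique continuous extension of the classical solution map. Two such developments satisfy
\begin{equation}\label{lip}
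\sum_{l=0}^1\|\pa^l(Y-Y')\|_{L^\infty L^2}\le C\big(\|\bY-\bY'\|_{H^1}+\|\bn-\bn'\|_{L^2}\big).
\end{equation}
\end{theorem}

\begin{theorem}[Optimality]\label{thm:sharp}
Let $s\le\frac52$. For every $\epsilon>0$ there is a smooth initial data set with $\cD<\epsilon$ whose development has unbounded curvature in $\{0<y^0<\epsilon\}$.
\end{theorem}

For $s<\frac52$ the example has $\bX(x)=(0,x)$. For $s=\frac52$ it uses a nearly degenerate parametrization, so it does not settle the critical problem for data in graph form.

\section{The normal gauge}

Let $\psi$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $\nu\ge1$ define data $(\bY^\nu,u_1^\nu)$ by applying $\psi(\langle D_x\rangle/\nu)$ to $(\bY-\bY_0,u_1)$. They are flat for $\nu=1$. A dot denotes $\nu\pa_\nu$. Let $u^\nu$ be the graph solution with these data, and let $w^\nu=\dot u^\nu$. On the slab $\cS=[-2,2]\times\T^3$ define
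\[
Y^\nu=(\Phi^\nu,u^\nu\circ\Phi^\nu),\qquad\dot\Phi^\alpha=-(g^{\alpha\beta}w\cdot\phi_\beta)\circ\Phi,\qquad\Phi|_{\nu=1}=\mathrm{Id}.
\]
Then $V^\nu=\dot Y^\nu$ is the normal component of $(0,w^\nu)$. From now on all quantities are regarded as functions of $z\in\cS$. Note that $\phi$ is an analytic function of $\pa Y$; we let $A$ denote analytic functions of $\pa Y$ as well.

Let $G_\nu$ be the inverse of the metric in the coordinates $z$, and put
\[
F_\nu=\dot G_\nu,\qquad\Box_\nu=\pa_\alpha G_\nu^{\alpha\beta}\pa_\beta,\qquad\nabla_\nu a=G_\nu^{\alpha\beta}\pa_\alpha a\,\pa_\beta.
\]
We write $F\cdot\pa$ for any of the four vector fields $F^{\alpha\beta}\pa_\beta$.

\begin{lemma}
On $\cS$ we have $\Box_g=\Box_\nu$. With the vector fields $Z_\nu=\nabla_\nu\pa Y^\nu$,
\begin{equation}\label{struct}
F_\nu\cdot\pa=AV^\nu Z_\nu,\qquad\Box_\nu V^\nu=A\,Z_\nu(V^\nu)+A\,V^\nu Z_\nu(\pa Y^\nu).
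\end{equation}
\end{lemma}

\begin{proof}
Since $V$ is normal, $\dot g_{\alpha\beta}=-2\mathbf m(V,\pa_\alpha\pa_\beta Y)$. This gives the formula for $F$. By \eqref{min} the trace of $\dot g$ vanishes, so $\det g=-1$ and $\Box_g=\Box_\nu$. Finally $V=Aw$ and $w=AV$, so the last identity follows from \eqref{lin} for $w$ and $\phi$.
\end{proof}

\section{Existence of solutions: The continuity argument}

A \emph{slice} is a smooth graph $\{t=\tau(x)\}$ with $|\nabla\tau|\le\frac1{100}$. Let $\sE(f)$ be the supremum of $\|f\|_{L^2(\Sigma)}+\|\pa f\|_{L^2(\Sigma)}$ over the slices $\Sigma\subset\cS$. Let $\sE_0(f)$ be the same norm on the slice carrying the data. For $j\ge1$ let $\cF_j^\nu$ be the set of components of
\[
\nu^{-j}\pa_y^j\phi^\nu\quad\text{and}\quad\nu^{2-j}\pa_y^{j-1}w^\nu,
\]
and let $\cF_0^\nu$ consist of the components of $\phi^\nu$.

\begin{proposition}\label{prop:boot}
Suppose that the smooth family $Y^\nu$ exists on $\cS$ for $1\le\nu\le\nu_*$, and that
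\begin{equation}\label{B}
\sE(f)\le\ve\nu^{2-s_0}\quad(f\in\cF_j^\nu,\ 1\le j\le M),\qquad\sE(\pa^jV^\nu)\le\ve\nu^{j+1-s_0}\quad(j<M).
\end{equation}
Then the following hold at $\nu=\nu_*$, with constants independent of $\nu_*$.
\begin{enumerate}
\item[(a)] $\max\sE(f)\les\max\sE_0(f)$, the maxima being over $\cF_1^\nu\cup\dots\cup\cF_M^\nu$.
\item[(b)] Every smooth solution of \eqref{lin} satisfies $\sE(\pa_y^jw)\les\sum_{i\le j}\nu^{j-i}\sE_0(\pa_y^iw)$ for $j<M/2$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $d_\nu=\|\dot\bY{}^\nu\|_{L^2}+\nu^{-1}\|\dot u_1^\nu\|_{L^2}$. Then $d_\nu\les\cD\nu^{-s}$ and $\int\nu^{2s}d_\nu^2\frac{d\nu}\nu\les\cD^2$. On the initial slice, the equation expresses $\pa_y^j\phi$ as a polynomial in tangential derivatives of $(\pa\bY^\nu,u_1^\nu)$ of total order $j$, with analytic coefficients. Moser's inequality, applied to these expressions and to their $\nu$-derivatives, gives
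\[
\sE_0(\pa_y^jw^\nu)\les\nu^{j+1}d_\nu,\qquad\sE_0(f)\les\cD\nu^{2-s_0}\quad(f\in\cF_j^\nu,\ j\ge1).
\]
As long as \eqref{B} holds, (a) thus gives its first bound with $O(\cD)$ in place of $\ve$. The same follows for the second bound from $V=Aw$, the chain rule and the Gagliardo--Nirenberg inequalities. Here the term $w\,\pa\phi$ is estimated in $L^6\times L^3$, using $\|\pa^2Y^\nu\|_{L^3(\Sigma)}\le\int\|\pa^2V^\rho\|_{L^3(\Sigma)}\frac{d\rho}\rho\les\ve$. For $\cD\ll\ve$ this improves \eqref{B}.

Under \eqref{B}, each $u^\nu$ is bounded in $C^{M-3}$ on a region between two spacelike graphs, locally uniformly in $\nu$. By the classical theory, such a solution with smooth data is smooth, extends to a slightly larger region, and persists there with smooth dependence on the data. So the set of $\nu_*$ for which the family exists and satisfies \eqref{B} is open and closed. Hence it is $[1,\infty)$.

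Now set $X^\nu=\bX^\nu(x)+te_0$ and $\mathbf Y^\nu=(X^\nu,u^\nu(X^\nu))$ for $|t|\le1$. Its level sets of $t$ correspond to slices in $\cS$. We have $\dot{\mathbf Y}=(\dot X,w+\phi\dot X)$, so (b) gives
\[
\|\pa^j\dot{\mathbf Y}^\nu\|_{L^\infty L^2}\les\nu^{\max(j,1)}d_\nu,\qquad j\le M/2.
\]
By Schur's test, for $2<s'<M/2-1$ and $l\le2$,
\[
\|\pa^l(\mathbf Y^{\nu_2}-\mathbf Y^{\nu_1})\|^2_{L^\infty H^{s'-l}}\les\int_{\nu_1}^{\nu_2}\nu^{2s'}d_\nu^2\,\frac{d\nu}\nu .
\]
Taking $s'=s$, we get a limit $Y$ satisfying \eqref{main}. It solves \eqref{min}, since the convergence is in $C^1$ and the second derivatives converge in $L^\infty L^2$. For smooth data a large $s'$ shows that $Y$ is a classical solution, hence smooth. The convergence is uniform on compact sets of data, and each $\mathbf Y^\nu$ depends continuously on the data. This proves continuity.

For \eqref{lip}, differentiate $\mathbf Y^\nu$ along the segment joining two data $(\bY,u_1)$. Apply (b) with $j=0$, and estimate the products of $\pa\phi$ with the variation of $\bX$ in $L^3\times L^6$. Then let $\nu\to\infty$.
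\end{proof}

We prove Proposition \ref{prop:boot} in six steps. Step 1 introduces the function spaces and a hypothesis at each scale $T\le1$. Steps 2--4 deduce from it the product estimate and the $\ell^4$ bound. Step 5 improves the hypothesis, so that it holds up to $T=1$. Step 6 gives the energy estimates. From now on we assume \eqref{B}.

\subsection{Extension in time}
Let $\tilde f$ be a compactly supported Seeley extension \cite{Se} of a function $f$ on $\cS$. Put
\[
\mathbb Ef=\sum_\mu\psi\big(\mu(|t|-2)_+\big)P_\mu^2\tilde f,\qquad\nu(t)=\min\big(\nu,1/(|t|-2)_+\big).
\]
This extends $f$ and is supported in $|t|\le3$. At time $t$ it contains only the frequencies $\mu\le1/(|t|-2)_+$. Therefore, if $\sE(\pa^jf)\le\alpha\nu^j$ for $j<J$, then
\begin{equation}\label{ext}
\|\mathbb Ef(t)\|_{L^2}\les\alpha,\qquad\|\pa^{j+1}\mathbb Ef(t)\|_{L^2}\les\alpha\,\nu(t)^j\quad(j<J).
\end{equation}
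Replace $V^\nu$ by $\mathbb EV^\nu$ and put $Y^\nu=Y_0+\int_1^\nu V^\rho\frac{d\rho}\rho$. Define $G_\nu,F_\nu,\Box_\nu,Z_\nu$ from $Y^\nu$ as before. For $\nu>\nu_*$ set $G_\nu=G_{\nu_*}=G$, and write $\Box=\Box_{\nu_*}$.

The two identities \eqref{struct} now hold with errors $e_1^\nu\cdot\pa$ and $e_2^\nu$, supported in $2\le|t|\le3$. By \eqref{ext}, H\"older's inequality and Gagliardo--Nirenberg, for $j\le M/2$,
\begin{gather}
|\pa^jV^\nu|\les\ve\nu^{j-1-\sigma},\qquad|\pa^jF_\nu|\les\ve\nu^{j-\sigma},\qquad\|\pa G\|_{L^\infty L^3}+\|\pa G\|_{L^1(|t|>2)L^\infty}\les\ve,\label{crude}\\
|\pa^je_1^\nu|\les\ve\nu^{1-s_0}\nu(t)^{j+\frac32},\qquad\|\pa^je_2^\nu(t)\|_{L^2}\les\ve\nu^{1-s_0}\nu(t)^{j+1}.\label{err0}
\end{gather}
In particular,
\begin{equation}\label{err}
\|\pa^je_1^\nu\|_{L^pL^\infty}+\|\pa^je_2^\nu\|_{L^pL^3}\les\ve\nu^{j-1-\sigma+4\delta},\qquad\|e_2^\nu\|_{L^pL^2}\les\ve\nu^{1-s_0+4\delta}.
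\end{equation}

\section{Step 1: Function spaces adapted to the metric}

\subsection{Definitions}
Let
\[
\cP=\sum_\la P_\la\Box_{\la^{1-\delta}}P_\la,\qquad L=\Lambda^{-\frac12}\cP\Lambda^{-\frac12},\qquad L_\rho=\Lambda^{-\frac12}\Box_\rho\Lambda^{-\frac12}.
\]
The operator $L$ is symmetric, of order one, and has smooth coefficients, so it is essentially self-adjoint. For $\ell\le1$ define Hilbert spaces $\cH^\beta_\ell$ and related norms by
\[
\|v\|_{\beta,\ell}=\|\langle\ell L\rangle^\beta v\|_0,\qquad\cE_\ell(v)=\ell^{-1}\|v\|^2_{b,\ell},\qquad\|E\|_{\cY_\ell}=\ell\sup_{1-b\le\beta\le b}\|E\|_{\cH_\ell^\beta\to\cH_\ell^{\beta-1}}.
\]
We drop $\ell$ when it is clear. For $\ell'\le\ell$ and $\beta\ge0$,
\begin{equation}\label{mono}
\|v\|_{\beta,\ell'}\le\|v\|_{\beta,\ell}\le(\ell/\ell')^\beta\|v\|_{\beta,\ell'},\qquad\|E\|_{\cY_{\ell'}}\le\|E\|_{\cY_\ell}.
\end{equation}

The $\la$-th term of $L$ has a kernel $O(\la^5\langle\la(z-z')\rangle^{-10})$. So $\|v\|_{\beta,\ell}\les\langle\ell\la\rangle^\beta\|v\|_0$ at frequency $\la$, for $0\le\beta\le1$. Moreover
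\begin{equation}\label{comm}
\|[L,a]v\|_0\les\|\pa a\|_{L^\infty}\|v\|_0,\qquad\|[L,a]v\|_0\les\sup_h\|v^h\pa a\|_0\quad\text{if $v$ has frequency $\la$}.
\end{equation}
Indeed, for the part of $a$ at frequencies $\ll\la$ both follow from the kernel bound. A part at frequency $\la'\gtrsim\la$ is the convolution of $\pa a$ with a kernel of mass $O(1/\la')$. It contributes a factor $\la/\la'$, which is summable by Schur's test.

By \eqref{comm} and interpolation, multiplication by $a$ has norm $\les\|a\|_{L^\infty}+\ell\|\pa a\|_{L^\infty}$ on $\cH^\beta_\ell$ for $|\beta|\le1$. We call this the \emph{Lipschitz bound}. It also holds for $\ell^2$-valued $a$. So, for cubes of side $\ell$,
\begin{equation}\label{pou}
\sum_Q\|\tilde\chi_Qv\|_{\beta}^2\les\|v\|_{\beta}^2,\qquad\Big\|\sum_Q\tilde\chi_Qv_Q\Big\|_\beta^2\les\sum_Q\|v_Q\|_\beta^2.
\end{equation}
If $\tau\ge1$, $0\le\beta\le b$ and $|a|+\frac\ell\tau|\pa a|\le1$, the Lipschitz bound at scale $\ell/\tau$ and the identity $L(av)=[L,a]v+aLv$ give
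\begin{equation}\label{high}
\|1_{|\ell L|\ge\tau}(av)\|_\beta\les\tau^{\beta-1}\ell\|[L,a]v\|_0+\tau^{\beta-b}\|v\|_b.
\end{equation}

At a dyadic scale $T\le1$ put $\|v\|^2_{X^{k,\beta}}=\sum_\la(\la+T^{-1})^{2k}\|P_\la v\|^2_{\beta,T}$. Let $\|a\|_\cM$ be the largest norm of multiplication by $a$ on the spaces $X^{1,\beta}$, $0\le\beta\le b$, and $X^{0,\beta}$, $|\beta|\le b$. For differential operators, including potentials, put
\[
\|E\|_\cW=T\sup_{1-b\le\beta\le b}\|E\|_{X^{1,\beta}\to X^{0,\beta-1}}.
\]
Thus $\cM$ is a Banach algebra and $\cW$ is an $\cM$-bimodule.

\subsection{The induction on scales}
The following quantity measures how far the metric can turn a wave of frequency $\la$ in a cube $Q$ of side $\ell$:
\[
r_\la(Q)=\sum_{j\le N}\int_1^{\la^{1-\delta}}\nu^\gamma\bar\nu^{-j}\Big(\frac\nu\la\|\chi_Q(\pa^jF_\nu\cdot\pa)P_\la\|_{\cY_\ell}+\min(1,\ell\nu)\|\chi_Q\pa^jF_\nu\|_{L^\infty}\Big)\frac{d\nu}\nu .
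\]
For a function $r$ on dyadic cubes let
\[
\|r\|_{q,T}=\sup_{Q_0\text{ of side }T}\Big(\sum_{I\subset I_{Q_0}}\ \max_{Q\subset Q_0,\ I_Q=I}r(Q)^q\Big)^{1/q},
\]
where $I$ runs over dyadic intervals of all lengths.

\begin{proposition}\label{prop:H}
For all dyadic $T\le1$, all $\la,\nu$, and all cubes $Q_0$ of side $T$,
\begin{equation}\label{H}
\|r_\la\|_{2,T}\le\ve^{\frac12}T^\gamma,\qquad\|\chi_{Q_0}V^\nu\|_{X^{1,b}}\le\ve^{\frac12}T^{\frac12}\nu^{1-s_0+4\delta}.
\end{equation}
\end{proposition}

Since the family is smooth, both left sides are $O(T)$ with a constant depending on the family. So \eqref{H} holds for very small $T$. We assume it at all scales below $T$, and will prove it at scale $T$ in Step 5. By \eqref{mono} and the boundedness of smooth cutoffs, it already holds at scale $T$ up to a constant factor. Until then, all scales $\ell$ are at most $T$.

For $|c(\nu)|\le1$ and $j\le N$, the first bound in \eqref{H} implies
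\begin{equation}\label{glob}
\Big\|\int_1^{\la^{1-\delta}}c(\nu)\nu^{1+\gamma}\bar\nu^{-j}(\pa^jF_\nu\cdot\pa)P_\la\frac{d\nu}\nu\Big\|_{\cY_\ell}\les\la\ve^{\frac12}\ell^\gamma.
\end{equation}
If $\ell\la\ge\la^{\delta/2}$, then $P_\la$ is local at scale $\ell$ and we sum over cubes by \eqref{pou}. Otherwise $\ell\nu\le1$, and the $L^\infty$ part of $r_\la$ suffices.

\subsection{Fourier multipliers}

\begin{lemma}\label{lem:crit}
If $S$ is bounded on $L^2$, or from $L^2$ to $\ell^2L^2$, then its norm on $\cH_\ell^\beta$, $|\beta|\le b$, is
\[
\les\|S\|_{L^2\to L^2}+\sum_{\ell'\le\ell\ \mathrm{dyadic}}\|[L,S]\|_{\cY_{\ell'}}.
\]
\end{lemma}

\begin{proof}
By duality and interpolation take $\beta=b$. Split $v$ into spectral pieces $v_\tau$ with $\langle\ell L\rangle\sim\tau$. Write
\[
Sv_\tau=1_{|\ell L|\le4\tau}Sv_\tau+1_{|\ell L|>4\tau}L^{-1}SLv_\tau+1_{|\ell L|>4\tau}L^{-1}[L,S]v_\tau .
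\]
The first two terms are summed by Schur's test, since $0<b<1$. The last has norm $\les\|[L,S]\|_{\cY_{\ell/\tau}}\|v_\tau\|_b$.
\end{proof}

\begin{lemma}\label{lem:mult}
If $q(D/\la)$ is supported at frequency $\la$ and $|\beta|\le b$, then
\[
\|q(D/\la)\|_{\cH^\beta_\ell\to\cH_\ell^\beta}\les\|q\|_{C^{C_\delta}},\qquad\|[L,q(D/\la)]\|_{\cY_\ell}\les\ve^{\frac12}\ell^\gamma\|q\|_{C^{C_\delta}}.
\]
\end{lemma}

\begin{proof}
Let $S_h=e^{ih\cdot D/\la}P_\la$. We claim that $S_h$ has norm at most a fixed $C_0$ on $\cH_\ell^\beta$, for all $\la$, whenever $\ve^{1/4}\ell^\gamma\langle h\rangle^N\le1$. For very small $\ell$ this follows from Lemma \ref{lem:crit}, because $\|[L,S_h]\|_{L^2\to L^2}\le C(G)\langle h\rangle$.

Assume the claim at scales below $\ell$, and let $(h,\ell)$ satisfy the condition. By \eqref{mono}, $S_{h+h'}$ has norm $\les\langle h'\rangle^{N/\gamma}$ at scale $\ell$, for every $h'$. By Fourier inversion, $e^{ih\cdot D/\la}q(D/\la)$ has norm $\les\|q\|_{C^{C_\delta}}$. Now expand $[L,S_h]$ by \eqref{exp}. Each term consists of an operator $\la^{-j}\int(\pa^jF_\nu\cdot\pa)P_{\la'}\frac{d\nu}\nu$, with $j\ge1$ and $\la'\sim\la$, between two such multipliers. So \eqref{glob} gives, for $\ell'\le\ell$,
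\[
\|[L,S_h]\|_{\cY_{\ell'}}\les\ve^{\frac12}\ell'^\gamma\langle h\rangle^N\le\ve^{\frac14}(\ell'/\ell)^\gamma.
\]
Lemma \ref{lem:crit} proves the claim at scale $\ell$. The same expansion gives the commutator bound.
\end{proof}

Consequently the spaces $X^{k,\beta}$ interpolate and dualize as usual. Functions that are smooth at scale $T$ belong to $\cM$, and \eqref{pou} holds in $X^{k,\beta}$ for cubes of side $T$. Commuting $P_\la$ with $L$, we also get
\begin{equation}\label{ell}
\|\cP\|_\cW\les1,\qquad\|v\|_{X^{1,b}}\les\|v\|_{X^{1,0}}+T\|\cP v\|_{X^{0,b-1}}.
\end{equation}
Next, $\cP-\Box_\rho=\sum_{\la'}\big(P_{\la'}(\Box_{\la'^{1-\delta}}-\Box_\rho)+[P_{\la'},\Box_\rho]\big)P_{\la'}$. Hence, for $\rho\ll\la^{1-\delta}$,
\begin{equation}\label{compare}
\|\chi(L-L_\rho)\tilde P_\la\|_{\cY_\ell}\les(1+\la\rho^{-1-\gamma})\,r.
\end{equation}
Here either $\chi=1$ and $r=\ve^{1/2}$; or $\ell\la\ge\la^\delta$, $\chi$ is a cutoff at scale $\ell$, and $r$ bounds $r_{\la'}(Q)$ for $\la'\sim\la$ and the cubes $Q$ of side $\ell$ near its support.

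\subsection{Traces}

\begin{lemma}\label{lem:trace}
Let $v$ have frequency $\la$. Let $\Sigma$ be a slice and $1_\Sigma^+$ the indicator function of its future.
\begin{enumerate}
\item[(a)] If $|\mathbf m(\zeta,\zeta)|\gtrsim\la^2$ on the Fourier support of $v$, then $\|v\|_0^2\les\la^{-1}\cE_\ell(v)$.
\item[(b)] $\|v\|^2_{L^2(\Sigma)}\les\cE_\ell(v)$.
\item[(c)] For $T=1$, multiplication by $1^+_\Sigma$ is bounded on $X^{0,1-b}$ and on $X^{0,b-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from Bernstein's inequality if $\la\ell\les1$. Otherwise, by Lemma \ref{lem:mult}, we may assume that the Fourier support lies in a ball $B(\zeta^*,c\la)$ with $c$ small. For $\rho=\la^{1-2\delta}$, \eqref{compare} gives $\|\Box_\rho v\|_{b-1}\les\la\ell^{-1}\|v\|_b$. Away from the cone, $\la^2\|v\|_0^2\les|\langle\Box_\rho v,v\rangle|$. This proves (a), and (b) follows there by Bernstein's inequality.

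Near the cone let $H=\sup_h\|v^h\|_{L^2(\Sigma)}$. Let $\eta$ be a smoothing of $1_\Sigma^+$ at scale $\ell/\tau$. Then $\|(1^+_\Sigma-\eta)v\|_0\les(\ell/\tau)^{1/2}H$. Together with \eqref{comm} and \eqref{high}, this gives
\begin{equation}\label{cut}
\|1_{\langle\ell L\rangle\sim\tau}(1_\Sigma^+v)\|_0\les\tau^{-\frac12}(\ell^{\frac12}H+\|v\|_b).
\end{equation}
The current $\operatorname{Re}(\bar v\,G_\rho Dv)$ has divergence $\operatorname{Im}(\bar v\Box_\rho v)$. Its flux through $\Sigma$ has size $\sim\la\|v\|^2_{L^2(\Sigma)}$, up to $O(c\la H^2)$. Applying this to all translates of $\Sigma$, and using \eqref{cut} and $1-b<\frac12$, we get
\[
H^2\les\ell^{-1}\|v\|_b\,(\ell^{\frac12}H+\|v\|_b).
\]
This proves (b).

For (c), write $v=\sum\tilde P_\la v_\tau$, with spectral pieces $v_\tau$ of $v$. Apply (b) and \eqref{cut}, which holds for any function of frequency $\la$, with $\ell=1/\tau$. We get
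\[
\|1_{\langle L\rangle\sim\tau'}(1_\Sigma^+\tilde P_\la v_\tau)\|_0\les\min(1,\tau/\tau')^{\frac12}\|v_\tau\|_0,\qquad\|\tilde P_\la v_\tau\|_{L^2(\Sigma)}\les\min(\tau,\la)^{\frac12}\|v_\tau\|_0.
\]
So $\|1_\Sigma^+v\|_{1-b}\les\|v\|_{1-b}$ and $H\les\la^\delta\|v\|_{1-b}$. An output frequency $\la'\not\sim\la$ involves only the frequencies $\gtrsim\la_*=\max(\la,\la')$ of $1^+_\Sigma$. This part of $1_\Sigma^+$ is $O(\langle\la_*\operatorname{dist}(\cdot,\Sigma)\rangle^{-2})$. Hence $\|P_{\la'}(1_\Sigma^+v)\|_{1-b}\les\la'^{\frac12-\delta}\la^\delta\la_*^{-\frac12}\|v\|_{1-b}$. Schur's test and duality finish the proof.
\end{proof}

By (b) and \eqref{high}, a function of frequency $\la$ satisfies
\begin{equation}\label{locen}
\cE_{\ell'}(\tilde\chi_Iv)\les\cE_\ell(v),\qquad|I|=\ell'\le\ell.
\end{equation}
Interpolating (b) with $L^2$ shows that $X^{0,1-b}$ embeds in $L^{1/(2\delta)}L^2$ with norm $\les T^{2\delta-1/2}$. Therefore, for vector fields $Z$ and functions $U$,
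\begin{equation}\label{Lp}
\|Z\|_\cW\les\|Z\|_{L^pL^\infty},\qquad\|U\|_\cW\les\|U\|_{L^pL^3},\qquad T\|\chi_{Q_0}U\|_{X^{0,b-1}}\les T^{\frac12}\|U\|_{L^pL^2}.
\end{equation}

\section{Step 2: Propagation on good cubes}

Fix input frequencies $\mu\le\la$, with $\mu$ large, and an output frequency $\la_3$. There are two cases:
\[
\text{(A)}\quad\la_3\sim\la\gg\mu,\qquad\qquad\text{(B)}\quad\la\sim\mu\gtrsim\la_3.
\]
Below, $\la'$ is $\mu$ or $\la$. Put
\[
K=\mu^\delta,\qquad\kappa=\min(\mu,\la_3),\qquad\theta_k=\frac\kappa\mu K^{-k-1}\quad(k\ge0).
\]
Losses $K^C$ are acceptable, but no loss in $\la$ is.

Fix a cube $Q_0$ of side at most $T$. Define a measure on the time axis by
\[
\Omega=\sum_I\max_Qr(Q)^2\,|I|^{-1}1_I\,dt.
\]
Here $Q\subset100Q_0$ runs over the cubes no larger than $Q_0$ with $I_Q=I$, and $r$ is the maximum of $r_{\la''}$ over $\la''\sim\mu,\la,\la_3$. By \eqref{H}, the total mass is at most $1$. A cube $Q$ of side $\ell$ near $Q_0$ is \emph{$\theta$-good} if
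\[
\Omega(20I_Q)\le K^{-4}\theta^2\qquad\text{and}\qquad\ell\mu\theta\ge K.
\]
On such a cube we truncate the metric at $\rho=\la'^{1-\delta}\theta\ge1/\ell$. Since $\rho\ge(\la'/\mu)^{1-\delta}$, we have $\la'\rho^{-1-\gamma}\le K/\theta$. Let $G_0$ be the value of $G_{1/\ell}$ at the center of $Q$. Then \eqref{compare} and the $L^\infty$ part of $r$ give, on $10Q$ and for cutoffs $\chi$ supported there,
\begin{equation}\label{good}
\|\chi(L-L_\rho)\tilde P_{\la'}\|_{\cY_\ell}\les K^{-1},\qquad|G_\rho-G_0|\les K^{-2}\theta,\qquad|\pa G_\rho|\les\la'\theta^2.
\end{equation}

A function is \emph{concentrated in $Q$} if it is negligible outside $aQ$ for some $a<10$. Up to a negligible error, $\tilde\chi_Qv$ is concentrated in $Q$ and has Fourier support within $c\la'\theta$ of that of $v$, for any fixed $c>0$. We will enlarge cubes and Fourier supports in this way $O_\delta(1)$ times. We take the increments so small that the cubes stay in $10Q$ and the supports grow by less than $\la'\theta$ in total.

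\begin{lemma}[Subdivision]\label{lem:sub}
Let $I$ be a dyadic interval and $\mu^{-1}\le\ell_0\le|I|/4$, with $\ell_0$ dyadic. On $3I$ there is a partition of unity whose terms are the $\chi_{I'}$ times smooth cutoffs at scale $|I'|$, with $\ell_0\le|I'|\le|I|/4$. It has $\les\log\mu\,(1+K^4\theta^{-2}\Omega(20I))$ terms. Each $I'$ has length $\ell_0$ or satisfies $\Omega(20I')\le K^{-4}\theta^2$.
\end{lemma}

\begin{proof}
Let $\Psi_\ell$ be the sum of the $\chi_{I'}$ over the intervals of length $\ell$ that meet $4I$ and violate this inequality. There are $\les K^4\theta^{-2}\Omega(20I)$ of them. On $3I\cap\operatorname{supp}\Psi_\ell$ we have $\Psi_{2\ell}=1$. So $1=(1-\Psi_{|I|/4})+\sum_{\ell_0\le\ell<|I|/4}\Psi_{2\ell}(1-\Psi_\ell)+\Psi_{\ell_0}$ on $3I$.
\end{proof}

\begin{lemma}[Frequency localization]\label{lem:loc}
Let $Q$ be $\theta$-good and $\chi$ a cutoff in $10Q$. Let $(q_i)$ be at most $\mu^{10}$ symbols at frequency $\la'$, with bounded overlap and $|\pa^jq_i|\les_j(\la'\theta)^{-j}$. Then, for $|\beta|\le b$,
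\[
\sum_i\|\chi q_i(D)v\|_\beta^2\les\|v\|_\beta^2,\qquad\|\chi[L,q_i(D)]\|_{\cY_\ell}\les K\theta^{-1}\Omega(20I_Q)^{\frac12}\le K^{-1}.
\]
The second bound also holds with $L_\rho$ in place of $L$.
\end{lemma}

\begin{proof}
Let $B$ be the norm of $S=(\chi q_i(D))_i$ on these spaces. Let $B'$ be the largest such norm for the families $(\la'\theta)^{|j|}q_i^{(j)}$, $|j|\le N$, with a slightly larger cutoff. In $\chi[L,q_i(D)]$ expand the levels $\nu\le\rho$ of the metric by \eqref{exp}; there $\bar\nu\le\la'\theta$. For the levels $\nu>\rho$ estimate the two products separately, using $\la'\rho^{-1-\gamma}\le K/\theta$. The definition of $r$ gives
\[
\|(\chi[L,q_i(D)])_i\|_{\cY_\ell}\les K\theta^{-1}\Omega(20I_Q)^{\frac12}B'\le K^{-1}B'.
\]
At a scale $\ell'\le\ell$ the same bound holds by \eqref{mono}, and Lemma \ref{lem:mult} gives the bound $\mu^{C_\delta}\ell'^\gamma$ as well. The commutator $[L,\chi]$ contributes $O(\ell'/\ell)$. By Lemma \ref{lem:crit}, $B\les1+K^{-1}(\log\mu)B'$. Iterate $O_\delta(1)$ times, and finish with the bound $\mu^{C_\delta}$ of Lemma \ref{lem:mult}.
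\end{proof}

Put $\cL_\rho=-\Box_\rho D_0^{-1}$.

\begin{lemma}[Modulation decomposition]\label{lem:dec}
Let $Q$ be $\theta$-good. Let $v$ have frequency $\la'$, with $|\zeta_0|\sim\la'$ on its Fourier support, be concentrated in $Q$, and satisfy $\|v\|_b\le1$. Then $v=\sum_\tau v_\tau+O_{\cH^{1/2}}(\mu^{-20})$, with dyadic $K\le\tau\les\mu^{20/\delta}$. The $v_\tau$ are concentrated in $Q$, have Fourier support within $\la'\theta$ of that of $v$, and satisfy
\[
\|v_\tau\|_b\les1,\quad\|v_\tau\|_0\les K\tau^{-b},\quad\ell\cL_\rho v_\tau=h_\tau+O_{\cH^{b-1}}(\mu^{-20}),\quad\|h_\tau\|_0\les\tau^{1-b}.
\]
The $h_\tau$ have the same Fourier localization as the $v_\tau$.
\end{lemma}

\begin{proof}
Put $v'=\la'^{1/2}\Lambda^{1/2}D_0^{-1}v$ and $\tilde L=L+(L_\rho-L)\tilde P_{\la'}\tilde\chi_Q$. By \eqref{good}, $\|\tilde L-L\|_{\cY_\ell}\les K^{-1}$. So $\ell\tilde L+i\tau$ maps $\cH^b_{\ell/\tau}$ onto $\cH^{b-1}_{\ell/\tau}$, with an inverse of norm $O(1/\tau)$. Let $u_\tau=i\tau(\ell\tilde L+i\tau)^{-1}v'$. Then $v'-u_\tau=(\ell\tilde L+i\tau)^{-1}\ell\tilde Lv'$, so
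\begin{equation}\label{res}
\|v'-u_\tau\|_{b,\ell/\tau}\les\tau^{-b},\qquad\ell\tilde Lu_\tau=i\tau(v'-u_\tau).
\end{equation}

Choose nested cutoffs $\Pi_k=q_k(D)\chi_k$ around the phase space support of $v$, at scales $\la'\theta$ and $\ell$. Up to negligible operators,
\[
[\tilde L,\Pi_k]=[L_\rho,\Pi_k]=[L_\rho,\Pi_k](1-\Pi_{k-1}).
\]
By Lemma \ref{lem:loc}, this commutator has $\cY_{\ell/\tau}$ norm $\les K^{-1}+\tau^{-1}\les K^{-1}$. Also $(\ell\tilde L+i\tau)(1-\Pi_k)u_\tau=-\ell[\tilde L,\Pi_k]u_\tau$, up to a negligible error. Induction gives $\|(1-\Pi_k)u_\tau\|_{b,\ell/\tau}\les K^{-k}+\la'^{-90/\delta}$.

Fix $k$ large. Then $\Pi_ku_\tau=u_\tau+O_{\cH^b}(\mu^{-20})$ and $\ell L_\rho\Pi_ku_\tau=\Pi_k\ell\tilde Lu_\tau+O_{\cH^{b-1}}(\mu^{-20})$. Take $v_\tau=\la'^{-1/2}\Lambda^{-1/2}D_0\Pi_k(u_\tau-u_{\tau/2})$, omitting $u_{\tau/2}$ in the first term. The claims follow from \eqref{res}, \eqref{mono} and Lemma \ref{lem:mult}.
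\end{proof}

Write $\hat\zeta=\zeta/\zeta_0$. A \emph{box} of direction $\omega=(1,\vec\omega)$ and aperture $\theta\le\theta_0$ is a set
\[
\{|\zeta_0-\zeta_0^*|\les\la'\theta_0,\ |\hat\zeta-\omega|\les\theta\},\qquad|\zeta_0^*|\sim\la',\quad\tfrac12\le|\vec\omega|\le2.
\]
Its velocity is $\mathbf c(\omega)=G_0\omega/(G_0\omega)^0$, a bi-Lipschitz function of $\omega$. Its \emph{rays} are the curves $(t,\mathbf x(t))$ whose tangent stays within $C_1\theta$ of $\mathbf c(\omega)$, where $C_1$ is a large constant.

\begin{lemma}[Transport]\label{lem:tr}
Let $Q$ be $\theta$-good. Let $v$ be concentrated in $Q$, with Fourier support in a box of aperture $\theta$. Let $W\ge0$ be supported in $\{t\in20I_Q\}$, with $W+|\pa W|\les\mu^{10}$. Then
\[
\int W|v|^2\les K^C\Big(\mu^{-5}+\sup_{\mathrm{rays}}\int W(t,\mathbf x(t))\,dt\Big)\cE_\ell(v).
\]
\end{lemma}

\begin{proof}
Let $a(z)$ be the supremum of $\int W\,dt$ over the rays ending at $z$. The set of rays is translation invariant, so $|\pa a|\les\mu^{10}$. Extending rays shows that, almost everywhere,
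\[
W_1:=\mathbf c\cdot\pa a\ge W+C_1\theta|\nabla_xa|.
\]
Normalize $\|v\|_b=1$, apply Lemma \ref{lem:dec}, and put $u=\la'D_0^{-1}v_\tau$. By the Fourier support of $u$ and \eqref{good},
\[
J:=\operatorname{Re}(\bar u\,G_\rho Du)=\zeta_0^*(G_0\omega)^0\,\mathbf c\,\big(|u|^2+O(K^{-1}|u|u^*)\big)+O(\la'\theta|u|u^*),
\]
up to a negligible error. Here $u^*$ is the convolution of $|u|$ with a kernel of bounded mass.

Let $H=\sup_h\int W_1^h|u|^2$. Integrate $\pa a^h\cdot J$ by parts. The error terms contribute $O(K^{-1}+C_1^{-1})\la'H$ and can be absorbed. This leaves
\[
H\les\sup_h|\langle\cL_\rho v_\tau,a^hu\rangle|\les\ell^{-1}(K\|a\|_{L^\infty}+\mu^{-10}).
\]
Since $\int W|v_\tau|^2\les H$, we can sum over the $O(\log\mu)$ values of $\tau$.
\end{proof}

\begin{corollary}[Transversality]\label{cor:bil}
Let $Q$ be $\theta$-good. Let $f,v$ have frequencies $\mu,\la$ and be concentrated in $Q$, with Fourier supports in boxes of directions $\omega,\omega'$ and apertures $\theta\le\theta'$. Put $\vartheta=|\omega-\omega'|$ and $\vartheta'=|\omega\cdot(\mathbf c(\omega)-\mathbf c(\omega'))|$. For a large constant $C_2$,
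\[
\sup_h\|fv^h\|_0^2\les K^C\cE_\ell(f)\cE_\ell(v)\cdot\begin{cases}\kappa\mu\theta/\vartheta&\text{if }\vartheta\ge C_2\theta',\\ \mu^2\theta^2/\vartheta'&\text{if }\vartheta'\ge C_2\theta'.\end{cases}
\]
\end{corollary}

\begin{proof}
The spatial Fourier support of $f$ lies in a $\kappa\times\mu\theta\times\mu\theta$ rectangle along $\vec\omega$. Hence
\begin{equation}\label{bern}
|f(t)|^2\les W_0*|f(t)|^2,\qquad W_0(x)=\kappa\mu^2\theta^2\langle\kappa x\cdot\vec\omega\rangle^{-4}\langle\mu\theta x\rangle^{-N}\ \text{(periodized)}.
\end{equation}
Apply Lemma \ref{lem:tr} to $v$ and then to $f$. It remains to bound $\int W_0(\mathbf x(t)-\mathbf x'(t))\,dt$ over a bounded time interval, for a ray of each box. In the first case a fixed component of $\mathbf x-\mathbf x'$ is monotone with speed $\gtrsim\vartheta$. In the second case $(\mathbf x-\mathbf x')\cdot\vec\omega$ is monotone with speed $\gtrsim\vartheta'$. This gives the two bounds.
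\end{proof}

\section{Step 3: The product estimate}

\begin{proposition}\label{prop:prod}
If $f,v$ have frequencies $\mu\le\la$, then
\[
\cE_\ell(P_{\la_3}(fv))\les\mu^{3+C\delta}\cE_\ell(f)\cE_\ell(v).
\]
\end{proposition}

We will estimate products in the weaker quantity $\cE'_\ell(h)=\ell^{-1}\|h\|^2_{1/2,\ell}$. In case (B) this loses at most $K^2$. In case (A), \eqref{high} with $\tau=\mu^3$ gives
\begin{equation}\label{up}
\|\chi_Qfv\|_b\les K^3\|\chi_Qfv\|_{1/2}+\|f\|_{L^\infty}\|v\|_b .
\end{equation}
The next lemma says that a product of waves at angle $\vartheta$ has modulation $\mu^2\vartheta^2/\kappa$, although the light cone is known only up to an error $\theta$.

\begin{lemma}\label{lem:core}
Let $Q$ be $\theta$-good and let $f,v$ be concentrated in $Q$. Let $f$ have Fourier support in a box of direction $\omega$ and aperture $\theta$, and $v$ in $\{|\eta_0-\eta_0^*|\les\la\theta_0,\ |\hat\eta-\omega|\les\vartheta\}$. Here $\theta\le\vartheta\les1$, and $\vartheta\les\theta_0$ in case (B). Assume that $|\zeta_0+\eta_0|\sim\la_3$ on the supports. Suppose that
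\[
\sup_h\|f'v'^h\|_0^2\le\mathcal T\,\cE_\ell(f')\cE_\ell(v')
\]
for all $f',v'$ concentrated in $Q$ with Fourier supports within $\mu\theta$ and $\la\theta$ of those of $f$ and $v$. Then
\[
\cE_\ell'(fv)\les K^C(\kappa\mu^2\theta^2+d\,\mathcal T)\,\cE_\ell(f)\cE_\ell(v),\qquad d=\mu^2\vartheta^2/\kappa .
\]
One can always take $\mathcal T\sim\ell\kappa\mu^2\theta^2$.
\end{lemma}

\begin{proof}
The last claim follows from \eqref{bern} and Lemma \ref{lem:trace}(b). Let $\rho_1=\mu^{1-\delta}\theta$. Let $\rho_2=\la^{1-\delta}\theta$ in case (A), and $\rho_2=\rho_1$ in case (B). Write $G^{(i)}=G_{\rho_i}$ and $\Gamma_i^\beta=\pa_\alpha G_{\rho_i}^{\alpha\beta}$. The symbol of $\cL_{\rho_i}$ is $\zeta_0G^{(i)}(\hat\zeta,\hat\zeta)-i\Gamma_i\cdot\hat\zeta$. Define $R$ by
\begin{equation}\label{id}
\cL_{\rho_2}(fv)=f\cL_{\rho_2}v+v\cL_{\rho_1}f+(\cL_{\rho_2}-\cL_{\rho_1})D_0^{-1}(vD_0f)+R(f,v).
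\end{equation}
With $\pi=\zeta+\eta$ and $H=G^{(2)}-G^{(1)}$, the symbol of $R$ is exactly
\begin{multline*}
-\frac{\zeta_0\eta_0}{\pi_0}G^{(2)}(\hat\zeta-\hat\eta,\hat\zeta-\hat\eta)+\zeta_0\big(H(\hat\zeta,\hat\zeta)-H(\hat\pi,\hat\pi)\big)\\
-i\Big(\Gamma_2\cdot(\hat\pi-\hat\eta)-\Gamma_1\cdot\hat\zeta-\frac{\zeta_0}{\pi_0}(\Gamma_2-\Gamma_1)\cdot\hat\pi\Big).
\end{multline*}
We have $\hat\pi-\hat\eta=\frac{\zeta_0}{\pi_0}(\hat\zeta-\hat\eta)$. So by \eqref{good} every term is $O(d)$ on $10Q$. Each term is a function of $z$ times a symbol that is smooth on the product of the two frequency regions, rescaled to unit size. Hence $\|R(f,v)\|_0\les d\sup_h\|fv^h\|_0$.

Normalize $\|f\|_b=\|v\|_b=1$ and decompose both functions by Lemma \ref{lem:dec}. The $O(\mu^{-20})$ errors are harmless, by the Lipschitz bound for the factor of frequency $\mu$. Consider $u=f_{\tau_1}v_{\tau_2}$. Put $\tau_*=\max(\tau_1,\tau_2)$ and $B=(\kappa\mu^2\theta^2/\ell)^{1/2}$. Place one factor in $L^2$ and the other in $L^\infty L^2$. Then \eqref{bern} gives
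\[
\|u\|_0\les KB\tau_*^{-b},\qquad\|f_{\tau_1}h^v_{\tau_2}\|_0+\|h^f_{\tau_1}v_{\tau_2}\|_0\les B\tau_*^{1-b},
\]
where $h^f,h^v$ are the source terms from that lemma. Also $\|u\|_0+d^{-1}\|R(f_{\tau_1},v_{\tau_2})\|_0\les\mathcal T^{1/2}/\ell$.

The third term of \eqref{id} vanishes in case (B). In case (A), the definition of $r$ bounds $\ell$ times this term in $\cH^{-1/2}$ by
\[
\mu\rho_1^{-1}K^{-2}\theta\,\|u'\|_{1/2}=K^{-1}\|u'\|_{1/2},\qquad u'=(\mu^{-1}D_0f_{\tau_1})v_{\tau_2}.
\]
By \eqref{compare}, $L-L_{\rho_2}$ is $O(K^{-1})$ in $\cY_\ell$ on $10Q$ at the output frequency $\la_3$. So, after conjugation by $\Lambda^{1/2}D_0^{-1}$, \eqref{id} controls $Lu$ up to an absorbable error. Split the spectrum of $\ell L$ at $\tau=\max(\tau_*,\ell d)$. We obtain
\begin{align*}
\|u\|_{1/2}&\les\tau^{\frac12}\|u\|_0+\tau^{-\frac12}\big(B\tau_*^{1-b}+d\,\mathcal T^{\frac12}\big)+K^{-1}\|u'\|_{1/2}\\
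&\les KB+(d\,\mathcal T/\ell)^{\frac12}+K^{-1}\|u'\|_{1/2}.
\end{align*}
There are $O(\log^2\mu)$ pairs $(\tau_1,\tau_2)$, and each $u'$ is a product of the original type. Iterate $O_\delta(1)$ times and finish with the Lipschitz bound.
\end{proof}

We will sum local estimates as follows. Subdivide $I_Q$ by Lemma \ref{lem:sub}. Suppose that $\cE'_{\ell'}(\chi_{Q'}fv)\le C_{I'}\cE_{\ell'}(f)\cE_{\ell'}(v)$ on each cube $Q'$ near $Q$ with $I_{Q'}=I'$. Localize both factors to $Q'$, and use \eqref{mono}, \eqref{pou} and \eqref{locen}, treating each length $\ell'$ separately. This gives
\begin{equation}\label{sum}
\cE'_\ell(\chi_Qfv)\les\log\mu\,\Big(\sum_{I'}C_{I'}\Big)\cE_\ell(f)\cE_\ell(v).
\end{equation}

\begin{lemma}[Nearly parallel waves]\label{lem:par}
Let $Q$ be $\theta_k$-good. Let $f,v$ have Fourier supports in boxes of aperture $\theta_k$ whose directions are within $C_2\theta_k$, and on which $|\zeta_0+\eta_0|\sim\la_3$. Then
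\[
\cE'_\ell(\chi_Qfv)\les K^C\mu^3\theta_k^2\,\cE_\ell(f)\cE_\ell(v).
\]
\end{lemma}

\begin{proof}
Put $m_k(I)=\theta_k^2+K^4\Omega(20I)$, which is $\sim\theta_k^2$ for a $\theta_k$-good cube. We prove the bound $(\log\mu)^{O_\delta(1)}K^C\mu^3m_k(I_Q)$ by downward induction on $k$, with the same $C$ at each step. Let $d_k=\mu^2\theta_k^2/\kappa$. If $\ell\les K^2/d_k$, Lemma \ref{lem:core} with the trivial value of $\mathcal T$ suffices. This covers all $k\ge1/\delta$.

Otherwise apply Lemma \ref{lem:sub} with $\theta=\theta_{k+1}$ and $\ell_0\sim K^2/d_k$. The cubes of side $\ell_0$ are $\theta_k$-good and have just been treated. The other cubes are $\theta_{k+1}$-good. On them we split $f$ and $v$ into boxes of aperture $\theta_{k+1}$; the pieces are square summable by Lemma \ref{lem:loc}.

Each box has $O(1)$ partners with direction within $C_2\theta_{k+1}$, and for these we use the induction hypothesis. It has $O(K^3)$ other partners. For these, Corollary \ref{cor:bil} gives $\mathcal T\les K^C\kappa\mu$, and Lemma \ref{lem:core} gives the constant $K^C\mu^3\theta_{k+1}^2$. By Cauchy--Schwarz, all cubes satisfy the bound with $m_{k+1}(I')$. Finally,
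\[
\sum_{I'}m_{k+1}(I')\les\log\mu\,\big(\theta_{k+1}^2+K^4\Omega(20I_Q)\big)\le\log\mu\;m_k(I_Q),
\]
so \eqref{sum} closes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:prod}]
Normalize $\cE_\ell(f)=\cE_\ell(v)=1$, so that $\|f\|^2_{L^\infty}\les\mu^3$. Suppose first that $\kappa\ell\les K^2$, which includes bounded $\mu$. Then we use the Lipschitz bound in case (A), and $\|P_{\la_3}h\|_0\les\la_3^{3/2}\|h\|_{L^2L^1}$ in case (B).

Otherwise \eqref{comm} and \eqref{high} in case (A), and the frequency of the output in case (B), give
\begin{equation}\label{wide}
\cE'_\ell(\tilde P_{\la_3}(fv))\les\kappa\sup_h\|fv^h\|_0^2+\kappa^3 .
\end{equation}
With Lemma \ref{lem:trace}(a), this settles the case in which one factor is supported away from the cone. By \eqref{pou} we may also localize to a cube $Q_0$ of side $\ell$.

Apply Lemma \ref{lem:sub} with $\theta=\theta_0$ and $\ell_0\sim K^2/\kappa$. It gives $\les K^C\mu^2/\kappa^2$ intervals. By \eqref{sum} it suffices to obtain the constant $K^C\kappa^3$ per interval. For the intervals of length $\ell_0$ this is the first paragraph; in case (B) we apply the $L^2L^1$ bound to their union.

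On the other intervals the cubes are $\theta_0$-good. Split $f$ and $v$ into boxes of aperture $\theta_0$. Since $\la\theta_0\sim\la_3/K$, each box has at most $K^C$ partners producing output at frequency $\la_3$. If their directions are $C_2\theta_0$ apart, we use \eqref{wide} and Corollary \ref{cor:bil}. If not, then $|\zeta_0+\eta_0|\sim\la_3$, and Lemma \ref{lem:par} applies. In both cases we get the constant $K^C\mu\kappa^2$ per interval. This is larger than $K^C\kappa^3$, but its sum over the intervals is still $K^C\mu^3$.
\end{proof}

\begin{lemma}[Gain for a narrow wave]\label{lem:sector}
In case (A), let $\theta=\theta_k$, let $Q$ be $\theta$-good, and let $f$ have Fourier support in a box of aperture $\theta$. Then, for every $v$ of frequency $\la$,
\[
\cE_\ell(\chi_Qfv)\les K^C\mu^3\theta^{\frac32}\cE_\ell(f)\cE_\ell(v).
\]
\end{lemma}

\begin{proof}
Normalize as before. Then $\|f\|_{L^\infty}^2\les\mu^3\theta^2$, so by \eqref{up} it suffices to bound $\cE'_\ell$. The part of $v$ away from the cone is handled by Lemma \ref{lem:trace}(a). Split the rest into $O(K)$ radial pieces, and dyadically by the distance $\vartheta$ from $\hat\eta$ to the direction $\omega$ of $f$. Lemma \ref{lem:par} covers $\vartheta\le C_2\theta$. For larger $\vartheta$ we use Lemma \ref{lem:core}, with $d=\mu\vartheta^2$.

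If $\vartheta\les\theta^{1/2}$, split $v$ into $O(K^C)$ boxes of aperture $\min(\vartheta/C_2,\theta_0)$. Corollary \ref{cor:bil} gives $d\,\mathcal T\les K^C\mu^3\theta\vartheta$, as required.

If $\vartheta\gg\theta^{1/2}$, split $v$ into boxes of aperture $\min(c\vartheta^2,\theta_0)$, with $c$ small. Consider a piece $v'$ of direction $\omega'$. We have $G_0(\omega-\omega',\omega-\omega')\sim\vartheta^2$ and
\[
\omega\cdot(\mathbf c(\omega)-\mathbf c(\omega'))=\frac{G_0(\omega,\omega)}{(G_0\omega)^0}-\frac{G_0(\omega,\omega')}{(G_0\omega')^0}.
\]
So one of $\vartheta'$, $|G_0(\omega,\omega)|$, $|G_0(\omega',\omega')|$ is $\gtrsim\vartheta^2$. In the first case we apply Corollary \ref{cor:bil}. In the second, \eqref{good} gives $\mu^2\vartheta^2\|f\|_0^2\les|\langle\Box_\rho f,f\rangle|\les\mu\cE_\ell(f)$, and we apply \eqref{bern}. The third case is the same, with $v'$ in place of $f$. In all three,
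\[
\sup_h\|fv'^h\|_0^2\les K^C\mu^2\theta^2\vartheta^{-2}\cE_\ell(f)\cE_\ell(v').
\]
The direction of $\zeta+\eta$ lies on the line through $\hat\zeta$ and $\hat\eta$. So a given output frequency confines $\omega'$ to a tube of length $O(\vartheta)$ and width $O(\vartheta^2)$. The products thus have Fourier supports with overlap $\les K^C/\vartheta$. Hence $d\,\mathcal T\les K^C\mu^3\theta^2/\vartheta\les K^C\mu^3\theta^{3/2}$.
\end{proof}

\section{Step 4: The $\ell^4$ bound for local multiplier norms}

For a cube $Q$ of side $\ell$ and a test frequency $\la$, define the seminorm
\[
\fb_Q(a)=\|\chi_Qa\tilde P_\la\|_{\cH^b_\ell\to\cH^b_\ell}+\|\chi_Qa\|_{L^\infty}.
\]
By interpolation and duality, it also bounds $\tilde P_\la\chi_Qa\tilde P_\la$ on $\cH^\beta_{\ell'}$ for real $a$, $|\beta|\le b$ and $\ell'\le\ell$.

\begin{proposition}\label{prop:l4}
Let $f$ have frequency $\mu\ll\la$, let $Q_0$ have side $T$, and let $\ell\le T$. Then
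\[
\sum_{|I|=\ell}\ \max_{Q\subset Q_0,\ I_Q=I}\fb_Q(f)^4\les\mu^{6+C\delta}\Big(1+\frac1{\mu\ell}\Big)\cE_T(f)^2.
\]
\end{proposition}

\begin{proof}
Normalize $\cE_T(f)=1$.

\emph{Reductions.} By Proposition \ref{prop:prod} and \eqref{locen}, each term is $\les K^C\mu^6$. This suffices if $\mu T\les K^3$. Cubes of side less than $K^3/\mu$ can be compared with the neighboring cubes of side $\sim K^3/\mu$. So assume $\mu\ell\ge K^3$. Discard the $O(K^6)$ intervals whose cubes are not $\theta_0$-good. Put
\[
\alpha_I=\ell^{-1}\|\tilde\chi_I\,\ell Lf\|^2_{b-1,\ell},\qquad\text{so that}\qquad\sum_I\alpha_I\les1.
\]
If $f$ is supported away from the cone, Lemma \ref{lem:trace}(a) gives $\sum_I\cE_\ell(\tilde\chi_If)\les1$, and Proposition \ref{prop:prod} finishes the proof.

Otherwise use successive smooth partitions to split $f$ into a tree of pieces $f_\omega$. At level $k$ they lie in boxes of aperture $\theta_k\ge\mu^{-1/3}$. There are $K^C$ pieces at level $0$, and each piece has $O(K^3)$ children. Write $\omega\sim\omega'$ for two children of the same parent, at level $k$, whose directions are $C_2\theta_k$ apart. Let
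\[
e_\omega(Q)=\ell^{-1}\|f_\omega\|^2_{L^2(20Q)}\les1,\qquad\hat\theta=\max\Big(\theta,\frac1{\mu\ell}\Big).
\]

\emph{Separated pieces rarely meet.} We claim that at each level, with $\theta=\theta_k$,
\begin{equation}\label{star}
\hat\theta^3e_\omega(Q)^2\les K^C\theta^3,\qquad\hat\theta^3\sum_{\omega\sim\omega'}\sum_I\max_Qe_\omega(Q)e_{\omega'}(Q)\les K^C.
\end{equation}
Let $R=\max(\ell,K/(\mu\theta))$, so that $\hat\theta\le\theta R/\ell$. Consider cells $B$, each the product of an interval $20I$ and a spatial cube of side $50R$ centered on an $R$-net. Put $e_\omega(B)=\ell^{-1}\|f_\omega\|_{L^2(B)}^2\les1$. Integrating \eqref{bern} over $20Q$ gives $e_\omega(Q)\les K^2(\ell/R)^2e_\omega(B)$ for the nearest cell, up to a negligible error. This proves the first bound.

For the second, apply Lemma \ref{lem:sub} to $I_{Q_0}$ with $\ell_0\sim KR/\theta$. If $\ell_0>T/4$, keep $I_{Q_0}$ undivided. There are $\les K^C\theta^{-2}$ intervals $I'$. We show that for the cells over each $I'$,
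\begin{equation}\label{cells}
\sum_{\omega\sim\omega'}\sum_Be_\omega(B)e_{\omega'}(B)\les K^C\frac R{\theta\ell}.
\end{equation}
If $|I'|\les\ell_0$, use $e_{\omega'}(B)\les1$ and $\sum_\omega\sum_Be_\omega(B)\les\ell_0/\ell$, which follows from Plancherel's theorem. Otherwise the cubes over $I'$ are $\theta$-good. On each of them, apply Lemma \ref{lem:tr} twice, with weights that are sums of bump functions on the cells. A ray of $\omega$ and a ray of $\omega'$ separate with speed $\gtrsim\theta$, so they share $O(R/(\theta\ell))$ cells. We sum over $\omega\sim\omega'$ and over the cubes by Lemma \ref{lem:loc}, \eqref{pou} and \eqref{locen}. This proves \eqref{cells}. The left side of the second bound in \eqref{star} is therefore
\[
\les K^C\Big(\frac{\theta R}\ell\Big)^3\Big(\frac\ell R\Big)^4\frac R{\theta\ell}\,\theta^{-2}=K^C.
\]

\emph{Local multiplier norms.} Let $Q$ be $\theta$-good, with $\theta=\theta_k$ and $I=I_Q$. The commutator bound in Lemma \ref{lem:loc} gives, at level $k$,
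\[
\cE_\ell(\tilde\chi_Qf_\omega)\les e_\omega(Q)+\alpha_I+K^2\theta^{-2}\Omega(20I).
\]
So Lemma \ref{lem:sector} implies
\begin{equation}\label{bQ}
\fb_Q(f_\omega)^2\les K^C\mu^3\big(\theta^{\frac32}e_\omega(Q)+\beta_I\big),\qquad\beta_I=\alpha_I+\Omega(20I)^{\frac12}+\mu^{-\frac12}.
\end{equation}
There are at most $\mu$ intervals, so $\sum_I\beta_I^2\les1$.

\emph{The broad--narrow decomposition.} Let $\mathfrak n$ be a seminorm. Comparing each child of a piece with the largest child gives
\[
\mathfrak n(\text{parent})\les\max_\omega\mathfrak n(f_\omega)+K^3\max_{\omega\sim\omega'}\min\big(\mathfrak n(f_\omega),\mathfrak n(f_{\omega'})\big).
\]
Iterate this for $\mathfrak n=\fb_Q$, down to the last level at which $Q$ is $\theta_k$-good. There are $O(1/\delta)$ levels, and the factor $K^3$ occurs at most once in each term. By \eqref{bQ} and \eqref{star}, the terms with a minimum give acceptable sums.

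It remains to sum $\theta^3\max_\omega e_\omega(Q)^2$ at the last level, where $\theta$ depends on $I$. One of three things happens there. If $\theta^2\le K^6\Omega(20I)$, or if $\theta\le K\mu^{-1/3}$, then $\theta^3\les K^C\beta_I^2$. Otherwise $\theta\le K^2/(\mu\ell)$. Then we continue to the bottom of the tree with the seminorm $e_\omega(Q)^{1/2}$. At all later levels $\theta\le K^2\hat\theta_k$. So the terms with a minimum are summed by the second bound in \eqref{star}. By the first bound, the final term is $\les K^C\mu^{-1}$, which is summable too.
\end{proof}

\section{Step 5: Closing the induction on scales}

\subsection{Multipliers}
Sum Proposition \ref{prop:prod} over the frequency of the other factor and of the output. This bounds multiplication by $P_\mu^2a$ on $X^{0,b}$ and $X^{1,b}$. On $X^{0,0}$ and $X^{1,0}$ the same bound follows from Bernstein's inequality and Lemma \ref{lem:trace}(b). By interpolation and duality,
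\begin{equation}\label{M}
\|a\|_\cM\les\sum_\mu\mu^{\frac32+C\delta}\cE_T(P_\mu a)^{\frac12}.
\end{equation}
Let $\nu\ge1/T$. By \eqref{B}, the frequencies $\mu>\bar\nu$ of $\chi_{Q_0}V^\nu$ are negligible. For the others we use \eqref{H} and \eqref{M}, and then sum over cubes by \eqref{pou}. If $\nu\le1/T$, then $V^\nu$ is smooth at scale $T$ and we use \eqref{crude}. For $j\le3N$ this gives the first of the bounds
\begin{equation}\label{MV}
\|\pa^jV^\nu\|_\cM\les\ve^{\frac12}\bar\nu^j\nu^{-1-\frac34\sigma},\qquad\|\pa^jA(\pa Y^\nu)\|_\cM\les\bar\nu^j.
\end{equation}
The second follows by integration in $\nu$, since $\pa Y^\nu-\pa Y_0$ is small in the algebra $\cM$.

\subsection{Vector fields}

\begin{lemma}\label{lem:W}
For $j\le2N$ and $\nu\le\nu'$,
\[
\|\nabla_{\nu'}\pa^jV^\nu\|_\cW+\|\pa^jF_\nu\cdot\pa\|_\cW\les\ve^{\frac12}\bar\nu^j\nu^{-1-\frac\sigma2},\qquad\|\Box-\cP\|_\cW\les\ve^{\frac12}.
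\]
\end{lemma}

\begin{proof}
Let $\Xi\ge\ve^{1/2}$ be the least constant such that the first sum is at most $\Xi\bar\nu^j\nu^{-1-\sigma/2}$. It is finite by smoothness. For $2N<j\le3N$ the same bound holds up to a constant by \eqref{crude}, since $\bar\nu^j\ge\nu^{j+2}$. Integration in $\nu$ and the Leibniz rule give
\begin{equation}\label{GZ}
\|\pa^{j+1}G_\nu\cdot\pa\|_\cW+\|\pa^jZ_\nu\|_\cW\les\Xi\bar\nu^j,
\end{equation}
where derivatives act on the coefficients. By \eqref{struct}, \eqref{MV}, \eqref{err} and \eqref{Lp}, the bound for $F_\nu$ holds with the constant $O(\ve^{1/2}\Xi)$.

Next,
\[
\Box-\cP=\sum_\la[\Box_{\la^{1-\delta}},P_\la]P_\la+\sum_\la\int_{\nu>\la^{1-\delta}}\pa_\alpha F_\nu^{\alpha\beta}\pa_\beta P_\la^2\,\frac{d\nu}\nu .
\]
The first sum is $O(\ve^{1/2})$ in $\cW$, by \eqref{exp} and \eqref{glob}. In the second, the output has frequencies $\les\nu^{1+2\delta}$ up to a negligible error. So the integrand is $O(\Xi\nu^{2\delta-\sigma/2})$, which is summable in $\nu$ and $\la$. Thus $\|\Box-\cP\|_\cW\les\Xi$, and $\|\Box\|_\cW\les1+\Xi$.

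For $a=\pa^jV^\nu$, formula \eqref{Q0} and the definition of $F$ give
\begin{equation}\label{grad}
\begin{aligned}
2\nabla_{\nu'}a&=[\Box,a]-(\Box a)-2\int_{\nu'}^{\nu_*}\pa_\alpha a\,F_\rho^{\alpha\beta}\pa_\beta\,\frac{d\rho}\rho,\\
(\Box a)&=\pa^j(\Box_\nu V^\nu)-[\pa^j,\Box_\nu]V^\nu+\int_\nu^{\nu_*}\pa_\alpha(F_\rho^{\alpha\beta}\pa_\beta a)\,\frac{d\rho}\rho .
\end{aligned}
\end{equation}
Insert \eqref{struct} in the second line. Apart from $\pa^je_2^\nu$, every term there has the form $a_1Z(a_2)$. Here $Z$ is one of the vector fields in \eqref{GZ}, or $F_\rho\cdot\pa$, or $\pa F_\rho\cdot\pa$. The functions $a_1,a_2$ are products of the multipliers in \eqref{MV}, and one of them contains a factor $\pa^iV^\nu$. As an operator, $Z(a_2)=[Z,a_2]$. So each term is bounded in $\cW$ by the product of the norms of its factors. Counting derivatives, we find that $\nabla_{\nu'}a$ satisfies the bound with the constant $O(\ve^{1/2}(1+\Xi))$. Hence $\Xi\les\ve^{1/2}(1+\Xi)$, and the lemma follows.
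\end{proof}

In particular, \eqref{ell} holds with $\Box$ in place of $\cP$.

\subsection{Improving the bound for $V$}
By \eqref{B}, \eqref{ext}, \eqref{crude} and $H^1\subset L^6$,
\[
\big\||\pa V^\nu|+T^{-1}|V^\nu|+|\pa G||V^\nu|\big\|_{L^2(2Q_0)}\les\ve T^{\frac12}\nu^{1-s_0}.
\]
This bounds $\|\chi_{Q_0}V^\nu\|_{X^{1,0}}$ and $T\|[\Box,\chi_{Q_0}]V^\nu\|_0$. If $\nu\le1/T$, then $T\|\pa^2V^\nu\|_{L^2(2Q_0)}$ satisfies the same bound, and hence so does $\|\chi_{Q_0}V^\nu\|_{X^{1,b}}$.

Let $\nu\ge1/T$. By \eqref{grad} with $j=0$, and Lemma \ref{lem:W},
\[
\Box V^\nu=EV^\nu+E'\pa V^\nu+e_2^\nu,\qquad\|E\|_\cW+\bar\nu\|E'\|_\cW\les\ve^{\frac12},
\]
where $E,E'$ are differential operators. On the support of $\chi_{Q_0}$ we may replace $V^\nu$ by $\tilde\chi_{Q_0}V^\nu$, on which $\pa$ costs at most $\bar\nu$. Now \eqref{ell}, \eqref{H}, \eqref{Lp} and \eqref{err} give
\[
\|\chi_{Q_0}V^\nu\|_{X^{1,b}}\les\ve T^{\frac12}\nu^{1-s_0+4\delta}.
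\]
This proves the second bound in \eqref{H} at scale $T$.

\subsection{Improving the bound for $r_\la$}
For bounded $\la$, \eqref{crude} gives $r_\la(Q)\les\ve\ell$, which suffices. Let $\la$ be large and $\nu\le\la^{1-\delta}$. Define
\[
\fb^\nu(Q)=\sum_{j\le N+5}\nu^{1+\frac\sigma2}\bar\nu^{-j}\cdot
\begin{cases}
\sum_{Q'\subset10Q}\fb_{Q'}(\pa^jV^\nu)+\|\pa^je_2^\nu\|_{L^p(10I_Q)L^3},&\ell\nu\ge1,\\
\ell\nu\|\pa^jV^\nu\|_{L^\infty(10Q)},&\ell\nu<1,
\end{cases}
\]
where $Q'$ has the same side $\ell$ as $Q$. Put $\fb=\int\fb^\nu\frac{d\nu}\nu$.

For each of the $O(\log\nu)$ scales $\ell\ge1/\nu$, apply Proposition \ref{prop:l4} to the frequency pieces of $\pa^j(\tilde\chi_{Q_0}V^\nu)$. By \eqref{H}, the $\ell^4$ norm of $\fb_Q(\pa^jV^\nu)$ at that scale is
\[
\les\ve^{\frac12}\nu^{1-s_0+4\delta}\sum_{\mu\le\bar\nu}\mu^{j+\frac12+C\delta}(1+\nu/\mu)^{\frac14}\les\ve^{\frac12}\bar\nu^j\nu^{-1-\sigma+C\delta}.
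\]
The term with $e_2^\nu$ is summed by \eqref{err}. A scale $\ell<1/\nu$ reduces to the scale $1/\nu$ with the summable factor $(\ell\nu)^{3/4}$. If $T\nu<1$ we use \eqref{crude} instead. Altogether,
\begin{equation}\label{b4}
\|\fb^\nu\|_{4,T}\les\ve^{\frac12}\nu^{-\frac\sigma3}\min(1,T\nu),\qquad\|\fb\|_{4,T}\les\ve^{\frac12}T^{\frac\sigma3}.
\end{equation}

We next localize Lemma \ref{lem:W}. We claim that for $1\le j\le N+1$ and $\nu\le\nu'\le\la^{1-\delta}$,
\begin{equation}\label{locW}
\la^{-1}\|\chi_Q(\nabla_{\nu'}\pa^jV^\nu)P_\la\|_{\cY_\ell}\les\bar\nu^{j-1}\fb^\nu(Q).
\end{equation}
For $\ell\nu<1$ this is the $L^\infty$ bound on the coefficients. For $\ell\nu\ge1$ use \eqref{grad}. The output has frequency $\la$, and all the multipliers in \eqref{grad} preserve this frequency, up to negligible errors. The other factors are differential operators. So we may insert $\tilde\chi_Q$ next to the factor $\pa^iV^\nu$, and bound that factor by its local multiplier norm. We bound the remaining factors by \eqref{MV} and Lemma \ref{lem:W}. These bounds pass from scale $T$ to scale $\ell$ by interpolation and \eqref{mono}. This proves \eqref{locW}.

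Let $r^\nu(Q)$ be the integrand in the definition of $r_\la(Q)$, and suppose that $\ell\nu\ge1$. By \eqref{struct}, apart from $\pa^je_1^\nu\cdot\pa$, the field $\pa^jF_\nu\cdot\pa$ is a sum of terms
\[
\pa^{j_1}(AV^\nu)\int_1^\nu(\pa^{j_2}G_\nu^{\alpha\beta})(\pa_\alpha\pa^{j_3+1}V^\rho)\,\pa_\beta\,\frac{d\rho}\rho,\qquad j_1+j_2+j_3=j.
\]
The first factor has local multiplier norm $\les\bar\nu^{j_1}\nu^{-1-\sigma/2}\fb^\nu(Q)$. In the norm of \eqref{locW}, the integral is $\les\bar\nu^{j_2+j_3}\fb(Q)$. For $j_2=0$ this is \eqref{locW}. For $j_2\ge1$ it follows from \eqref{GZ}, since $\pa^{j_3+2}V^\rho$ has local multiplier norm $\les\bar\nu^{j_3+1}\fb^\rho(Q)$. The $L^\infty$ norms are estimated in the same way. By \eqref{err0} and \eqref{Lp}, $e_1^\nu$ contributes $O(\ve\nu^{-\sigma/2})$ to $\|r^\nu\|_{2,T}$. The other terms thus contribute $\les\fb^\nu(Q)\fb(Q)$ to $r^\nu(Q)$.

For $\ell\nu<1$, the $\cY_\ell$ part of $r^\nu$ is bounded by the $L^\infty$ part. This reduces to the scale $1/\nu$, with the summable factor $(\ell\nu)^{1/2}$. If $T\nu<1$ we use \eqref{crude}. By H\"older's inequality and \eqref{b4},
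\[
\|r^\nu\|_{2,T}\les\ve\nu^{-\frac\sigma3}\min(1,T\nu),\qquad\|r_\la\|_{2,T}\les\ve T^{\frac\sigma3}.
\]
This proves the first bound in \eqref{H} at scale $T$, and completes the proof of Proposition \ref{prop:H}.\qed

\section{Step 6: Energy estimates}

We now take $T=1$ and $\nu=\nu_*$. Let $X$ and $X'$ be the spaces of restrictions to $\cS$ of $X^{1,b}$ and $X^{0,b-1}$. By Lemma \ref{lem:trace}(c), extension by zero is bounded on $X'$. On $\cS$, the $\cM$ norm means the least norm of an extension, and the $\cW$ norm means the operator norm from $X$ to $X'$. By Step 5,
\[
\|A\|_\cM+\|\Box\|_\cW\les1,\qquad\|\nabla\phi\|_\cW\les\ve^{\frac12}.
\]

\begin{lemma}\label{lem:en}
For smooth $v$ on $\cS$, $\ \sE(v)+\|v\|_X\les\sE_0(v)+\|\Box v\|_{X'}$.
\end{lemma}

\begin{proof}
Continue $v$ outside $\cS$ as a solution of $\Box v=0$, and cut it off at unit scale. By \eqref{crude}, the classical energy estimate applies there. The extension lies in $H^2$. So \eqref{ell} for $\Box$ gives
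\begin{equation}\label{XE}
\|v\|_X\les\sE(v)+\|\Box v\|_{X'}.
\end{equation}
Let $a=|\det(\mathbf m+\phi\cdot\phi)|^{-1/2}$. The timelike vector field $S=a\,\pa_{y^0}$ is divergence free. So the divergence of its energy current is
\[
(Sv)\Box v+\tfrac12(\mathrm{Lie}_Sg)(\nabla v,\nabla v)=(Sv)\Box v+a\langle d\phi_0,dv\rangle\cdot\langle du,dv\rangle+\langle da,dv\rangle\pa_{y^0}v.
\]
This has the form $A\,\pa v\,\big(\Box v+A\langle d\phi,dv\rangle\big)$. Integrate it between the initial slice and any other slice. We have $\pa v\in X^{0,b}\subset X^{0,1-b}$, so Lemma \ref{lem:trace}(c) and duality give
\[
\sE(v)^2\les\sE_0(v)^2+\big(\|\Box v\|_{X'}+\ve^{\frac12}\|v\|_X\big)\|v\|_X .
\]
Combine this with \eqref{XE}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boot}]
By \eqref{lin} and \eqref{diff}, each $f\in\cF_j$ satisfies on $\cS$
\begin{equation}\label{tame}
\Box f=\sum A\,f_3\cdots f_k\,\langle df_1,df_2\rangle,\qquad f_i\in\cF_{j_i},\quad\sum j_i=j.
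\end{equation}
Let $E_j$ be the maximum of $\sE_0$ over $\cF_1\cup\dots\cup\cF_j$. We prove by induction on $j\ge1$ that, for $f\in\cF_j$,
\begin{equation}\label{ind}
\sE(f)+\|f\|_X\les E_j\quad(j\le M),\qquad\|f\|_\cM+\|\nabla f\|_\cW\les\ve^{\frac12}\quad(j\le M/2).
\end{equation}

In each term of \eqref{tame}, place a factor of highest order in $X$. The other factors have order at most $j/2$. If the chosen factor is $f_1$, use $\langle df_1,df_2\rangle=\nabla f_2(f_1)$, and similarly for $f_2$. Otherwise regard the bracket as the potential $[\nabla f_1,f_2]$. A term with a factor of order $j$ contains $\nabla\phi$, which is small, so it can be absorbed. Lemma \ref{lem:en} now gives the first bound in \eqref{ind}.

Let $j\le M/2$. By \eqref{B} and the chain rule, $f$ satisfies the hypothesis of \eqref{ext} with $\alpha\les\ve\nu^{2-s_0}$ and $J=M/2$. So $\Box\mathbb Ef$ is $O(\ve\nu^{2-s_0+4\delta})$ in $L^pL^2$ outside $\cS$. On $\cS$ it is $O(\ve\nu^{2-s_0})$ in $X'$. By \eqref{ell} and \eqref{Lp}, $\|\mathbb Ef\|_{X^{1,b}}\les\ve\nu^{2-s_0+4\delta}$. The frequencies above $\bar\nu$ are negligible, so \eqref{M} gives
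\[
\|f\|_\cM\les\ve\nu^{-\sigma+C\delta}\le\ve.
\]
Finally, $2\nabla f=[\Box,f]-(\Box f)$. In \eqref{tame} one of $f_1,f_2$ has order less than $j$. So the potential $\Box f$ is $O(\ve^{1/2})$ in $\cW$. This completes the induction and proves (a).

For (b), $\nu^{-j}\pa_y^jw$ satisfies an equation of the form \eqref{tame}. Each term has exactly one factor $\nu^{-i}\pa_y^iw$ with $i\le j$, and its other factors lie in $\cF_0\cup\dots\cup\cF_{j-i}$. Place that factor in $X$, use \eqref{ind} for the others, and apply Lemma \ref{lem:en} by induction on $j$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Optimality: Proof of Theorem \ref{thm:sharp}}

It suffices to treat co-dimension one. The spheres $|x|^2+u^2=R(t)^2$, with $R(0)=1$ and $\dot R^2=1-R^6$, sweep out a timelike minimal hypersurface. Here the dot is $\pa_t$, and $R$ decreases to $0$ at a finite time $t_*$, where the curvature blows up. The induced metric is $-R^6dt^2+R^2d\omega^2$. So a causal curve covers an angle of at most $\int_0^{t_*}R^2\,dt=\pi/6$.

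Choose $U\in C_c^\infty(\R^3)$ equal to $\sqrt{1-|x|^2}$ for $|x|\le\frac34$. This cap has angular radius greater than $\pi/6$. By finite speed of propagation and scaling, the graph of $\eta U(x/\eta)$, starting at rest, cannot remain smooth up to time $\eta t_*$: its development contains the collapsing pole of a sphere. Its $H^s$ norm tends to $0$ with $\eta$ if $s<\frac52$.

For $s=\frac52$ we reparametrize this surface. Let $0<\alpha<1$ and $J\gg1$, and put
\[
\Psi(x)=\Big(\alpha+(1-\alpha)\,\psi\big(J^{-1}\log(1/|x|)\big)\Big)x
\]
near $x=0$, with $\psi$ nonincreasing. The factor in brackets is nondecreasing in $|x|$. So $\Psi$ extends by the identity to a diffeomorphism of $\T^3$, and it equals $\alpha x$ for $|x|\le e^{-J}$. The function $\pa^2\Psi$ is a sum of $O(J)$ bumps on dyadic annuli, of size $O(J^{-1}|x|^{-1})$. These are almost orthogonal in $H^{1/2}$, so $\|\Psi-\mathrm{Id}\|_{H^{5/2}}\les J^{-1/2}$.

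Take $\bY=(0,\Psi,\eta U(\Psi/\eta))$ and $\bn=\bn_0$. For small $\eta$ the last component is $\eta U(\alpha x/\eta)$, whose $H^{5/2}$ norm is $O(\alpha)$. Thus $\cD\les J^{-1/2}+\alpha$, and the curvature blows up by time $\eta t_*$. Choose $\alpha$ and $J^{-1}$ small, and then $\eta$ small.\qed

\end{document}
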